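\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\X}{\mathcal X}
\newcommand{\Ren}{\mathcal R}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}

\title{The distance to ill-posedness of subgaussian conic programs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
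Probabilistic analyses of Renegar's condition number have relied either on a continuous input distribution or on a format that stays away from the feasibility threshold. We remove both restrictions. For every closed convex cone in $\R^m$ and every $n\times m$ matrix with i.i.d.\ centered subgaussian entries, $m=O(n)$, the distance to ill-posedness is at most $t/\sqrt n$ with probability $O(t+e^{-cn})$. For self-dual cones no relation between $m$ and $n$ is needed. This extends the Rudelson--Vershynin theorem on the smallest singular value to convex cones, with both terms of optimal order. In particular, linear, second-order and semidefinite feasibility problems with random $\pm1$ coefficients are ill-posed with exponentially small probability. The main tools are a degree formula, which reduces the problem to the smoothing of a bounded number of entries, and a Littlewood--Offord inequality for support functions.
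\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is the probability that a random conic program is nearly ill-posed, for input distributions that need not have a density or any symmetry.

Amelunxen and Lotz~\cite{AL14} distinguish two traditions in the probabilistic study of condition numbers. One comes from complexity theory. It bounds the volume of thin tubes around the ill-posed inputs, and so controls the expected running time of algorithms, but it needs a continuous distribution. The other comes from random matrix theory. It allows general subgaussian entries, but for cones it has rested on concentration of measure, which says nothing about thin tubes when the input is near the feasibility threshold. The questions at the end of~\cite{AL14} ask whether methods of the second kind can give estimates of the first kind, and whether conic versions of the classical singular value estimates hold for subgaussian matrices.

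For linear equations the two traditions meet in a theorem of Rudelson and Vershynin~\cite{RV08}: an $n\times n$ matrix with i.i.d.\ centered subgaussian entries of variance one satisfies
\begin{equation}\label{eq:RV}
 \Prob\{\sigma_{\min}(A)\le\e\}\le K\sqrt n\,\e+e^{-cn}\qquad(\e\ge0).
\end{equation}
We prove the same estimate for conic programs.

\subsection{The convex feasibility problem}

Let $C\subseteq\R^m$ be a nonzero closed convex cone, with polar cone $C^\circ$ and metric projection $\Pi_C$. A matrix $A\in\R^{n\times m}$ defines the problems
\[
 \text{(P)}\quad \exists x\in C\setminus\{0\}:\ Ax=0,
 \qquad\qquad
 \text{(D)}\quad \exists y\in\R^n\setminus\{0\}:\ -A^Ty\in C^\circ .
\]
They are feasible exactly when the respective restricted singular values
\[
 \sigma(A):=\min_{x\in C\cap S^{m-1}}\|Ax\|,\qquad
 \sigma^*(A):=\min_{y\in S^{n-1}}\|\Pi_C(-A^Ty)\|
\]
vanish. Put $\rho(A):=\max\{\sigma(A),\sigma^*(A)\}$. The set of \emph{ill-posed inputs} is $\Sigma:=\{\rho=0\}$, and Renegar's condition number~\cite{Ren95} is $\Ren_C(A):=\|A\|/\dist(A,\Sigma)$, with the operator norm in both places. Since $\rho$ is $1$-Lipschitz, $\rho(A)\le\dist(A,\Sigma)$. For $C=\R^n$ both sides equal $\sigma_{\min}(A)$.

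For Gaussian input, (P) changes from feasible to infeasible as $n$ passes the \emph{statistical dimension} $\delta(C):=\E\|\Pi_C(g)\|^2$, where $g$ is a standard Gaussian vector~\cite{ALMT14}. The formats $n\approx\delta(C)$ therefore play the role of square matrices. Self-dual cones have $\delta(C)=m/2$.

\subsection{A small ball estimate for convex cones}

Throughout, $a$ is a subgaussian random variable with mean zero and variance one, the entries of $A$ are independent copies of $a$, and $N:=m+n$.

\begin{theorem}\label{thm:main}
For every $\beta\ge1$ there are $K,c>0$, depending only on $\beta$ and the law of $a$, such that the following holds. If $C\subseteq\R^m$ is a nonzero closed convex cone and $m\le\beta\max\{n,\delta(C)\}$, then for all $\e\ge0$,
\begin{equation}\label{eq:main}
 \Prob\{\dist(A,\Sigma)\le\e\}\le\Prob\{\rho(A)\le\e\}\le K\sqrt n\,\e+Ke^{-cN}.
\end{equation}
\end{theorem}

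The hypothesis holds for all cones when $m=O(n)$, and for self-dual cones in all formats. The cone need not be polyhedral, smooth or semialgebraic. Neither term can be improved beyond the constants, even for $C=\R^n$. The first is attained by Gaussian matrices~\cite{Ede88}, and the second by sign matrices with two equal rows. At $\e=0$ the theorem extends to cones the exponential singularity bound of Kahn, Koml\'os and Szemer\'edi~\cite{KKS95}.

\begin{corollary}\label{cor:ren}
Under the same hypotheses, $\Prob\{\Ren_C(A)\ge t\}\le K\sqrt{nN}/t+Ke^{-cN}$ for all $t>0$. There is an event $\Omega$ of probability at least $1-Ke^{-cN}$ with $\E[1_\Omega\log\Ren_C(A)]\le\log N+K$.
\end{corollary}

This is a weak average-case analysis in the sense of~\cite{AL17}. For discrete entries an exceptional set cannot be avoided. The interior-point method of~\cite{VRPH07} solves linear, second-order and semidefinite feasibility problems in $O(\sqrt m\log(m\Ren_C(A)))$ iterations. On $\Omega$ it therefore needs $O(\sqrt m\log N)$ iterations on average, which is the bound obtained for Gaussian input in~\cite{AB15}. Since the input may now be integral, there is also a consequence in the bit model, where exact semidefinite feasibility is not known to be decidable in polynomial time.

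\begin{corollary}\label{cor:sdp}
There is a deterministic polynomial time algorithm that, given symmetric matrices $A_1,\dots,A_n\in\{\pm1\}^{d\times d}$, decides whether some nonzero $X\succeq0$ satisfies $\tr(A_iX)=0$ for all $i$, and that for every $n$ and $d$ is correct on all but a fraction $Ke^{-c(n+d^2)}$ of the inputs.
\end{corollary}

\subsection{From discrete to continuous entries}

The proof of~\eqref{eq:RV} exposes $n-1$ rows and applies a Littlewood--Offord inequality to the last row and one hyperplane. For a cone, the hyperplane is replaced by the boundary of a random convex cone. This boundary may be curved or have exponentially many facets, and its relevant normal vector depends on the last row. Along these lines we only reach the scale $\e\approx1/n$, by means of an inequality for support functions (Section~\ref{sec:LO}).

To reach exponentially small scales, we detect the event $\rho(A)\le\e$ by a randomly tilted saddle point problem (Section~\ref{sec:cert}). Its solution $(x,y)$ is unique. A change of variables then writes the detection probability as a superposition of functions $J(A)e^{2\pi i\ip{\Theta}{A}}$, where $J$ is a polynomial and $\Theta=\xi x^T+y\zeta^T$. We can only estimate this superposition up to a factor $K^n$. But if $x$ and $y$ have no arithmetic structure, the frequencies $\Theta$ with $\ell$ large diagonal entries contribute at most $e^{-Ln}$, where $L\to\infty$ with $\ell$ (Sections~\ref{sec:fourier} and~\ref{sec:arith}). So if $T_i$ smooths the $i$th diagonal entry, a product $(1-T_1)\cdots(1-T_\ell)$ of bounded length has negligible expectation. Expanding the product expresses the discrete problem through problems in which at least one entry is continuous. In those, one passes from the scale $1/n$ to any smaller scale by integration (Section~\ref{sec:smooth}).

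\subsection{Context and contributions}

\subsubsection{Condition numbers and random matrices}
For linear programming, average-case and smoothed analyses are available for various continuous distributions; see~\cite{DST11,BA12,BC13}. The first analysis for general cones is due to Amelunxen and B\"urgisser~\cite{AB15}, who use a tube formula in the Grassmann manifold and need the row space of $A$ to be uniformly distributed. The bounds derived from Gordon's inequality~\cite{AL14,AL17} concern Gaussian matrices away from the threshold. For subgaussian entries, Tropp~\cite{Tro14} bounds $\sigma(A)$ from below when $n$ is a large multiple of $\delta(C)$, and Oymak and Tropp~\cite{OT18} prove that $\sigma(A)$ is universal to leading order. These results do not exclude that $A\in\Sigma$ with constant probability when $n\approx\delta(C)$. Tao and Vu~\cite{TV10} stress the importance of discrete distributions for the analysis of linear programming, and treat the matrix condition number. For square sign matrices very precise results are now available~\cite{Tik20,HC26}. We know of no earlier estimate like~\eqref{eq:main} for discrete entries and general cones, or for the semidefinite cone.

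\subsubsection{Contributions}
Besides Theorem~\ref{thm:main}, the new ingredients are the inequality for support functions (Proposition~\ref{prop:LO}), the absence of arithmetic structure in saddle points (Proposition~\ref{prop:arith}), and the smoothing principle (Proposition~\ref{prop:smooth}). The first may be compared with the Littlewood--Offord theorem for polytopes of O'Donnell, Servedio and Tan~\cite{OST19}, which allows arbitrary offsets but depends on the number of facets.

Several techniques are borrowed. The separate treatment of compressible vectors and the nets indexed by a least common denominator come from~\cite{RV08}. Reductions to a single row appear there and in~\cite{DST11}. The function $q$ of Section~\ref{sec:fourier} is a variant of a norm used by Tao and Vu~\cite{TV10}. We use Minty's parametrization~\cite{Min62}, and exchangeable pairs as in the concentration inequality approach to Stein's method~\cite{CGS11}. Lemma~\ref{lem:slice} follows the strategy of Campos, Jenssen, Michelen and Sahasrabudhe~\cite{CJMS25} for symmetric matrices, which builds on~\cite{Tik20}: one averages over a vector and splits according to an approximate rank. Inequality~\eqref{eq:cond} is a version of their Littlewood--Offord theorem for conditioned walks, for which we give a short proof.

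\section{Approximate certificates}\label{sec:cert}

We first reduce Theorem~\ref{thm:main} to the case $m=O(n)$ and show that vectors witnessing near ill-posedness are far from sparse. We then introduce the saddle point problem.

\subsection{Conventions}
The letters $c,K$ denote positive constants that depend only on $\beta$ and the law of $a$, unless stated otherwise, and may change from line to line. We may assume that $N$ is large. We write $B^k$ for the Euclidean unit ball, $g$ for a standard Gaussian vector and $\mathsf r$ for a vector of independent uniform signs. The Gaussian width of a set $Z$ is $\E\sup_{z\in Z}\ip gz$. We use standard concentration inequalities, Sudakov's minoration, and the bound
\begin{equation}\label{eq:norm}
 \Prob\{\|A\|\ge K\sqrt N+t\}\le2e^{-ct^2};
\end{equation}
see~\cite{Ver18}. Recall that $\|\Pi_C(v)\|=\dist(v,C^\circ)=\max_{x\in C\cap B^m}\ip vx$.

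\subsection{Spread vectors}

\begin{lemma}\label{lem:fixed}
Suppose that $\E\|\Pi_C(g)\|\ge\vartheta\sqrt m$ with $\vartheta>0$. Then for each $y\in S^{n-1}$,
\[ \Prob\{\|\Pi_C(-A^Ty)\|\le c\sqrt m\}\le Ke^{-cm}, \]
with constants depending only on $\vartheta$ and the law of $a$.
\end{lemma}

\begin{proof}
Let $X_1,\dots,X_k$ be independent copies of $-A^Ty$, and $\bar X:=k^{-1/2}\sum_iX_i$. The coordinates of $\bar X$ are i.i.d.\ and subgaussian, uniformly in $k$ and $y$. By the Berry--Esseen theorem, for $k$ large in terms of $\vartheta$, the coordinatewise quantile coupling with $g$ has mean square error at most $\vartheta^2/64$ in each coordinate. By Bernstein's inequality and Gaussian concentration, $\|\bar X-g\|\le\vartheta\sqrt m/4$ and $\|\Pi_C(g)\|>3\vartheta\sqrt m/4$ with probability at least $1-Ke^{-cm}$. As $\|\Pi_C(\cdot)\|$ is sublinear and $1$-Lipschitz,
\[
 \Prob\Big\{\|\Pi_C(X_1)\|\le\frac{\vartheta\sqrt m}{2\sqrt k}\Big\}^k
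 \le\Prob\Big\{\|\Pi_C(\bar X)\|\le\frac{\vartheta\sqrt m}2\Big\}\le Ke^{-cm}.\qedhere
\]
\end{proof}

Suppose that $m>\beta'n$ for a sufficiently large constant $\beta'\ge\beta$. Then $\delta(C)\ge m/\beta$, and Lemma~\ref{lem:fixed} applies because $(\E\|\Pi_C(g)\|)^2\ge\delta(C)-1$. A union bound over a net of $K^n$ points in $S^{n-1}$, together with~\eqref{eq:norm}, gives
\begin{equation}\label{eq:wide}
 \Prob\{\sigma^*(A)\le c\sqrt m\}\le Ke^{-cm},
\end{equation}
which implies~\eqref{eq:main}. After renaming $\beta'$, \emph{we assume from now on that $m\le\beta n$ and that $n$ is large.}

\begin{lemma}\label{lem:spread}
There are constants $\alpha\in(0,1)$ and $R_0\ge1$ such that the following holds with probability at least $1-Ke^{-cn}$. We have $\|A\|\le R_0\sqrt n$, and every pair of unit vectors $x\in C$, $y\in\R^n$ with $\|Ax\|\le1$ and $\|\Pi_C(-A^Ty)\|\le1$ satisfies $\|x\|_1,\|y\|_1\ge2\alpha\sqrt n$.
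\end{lemma}

\begin{proof}
The first claim is~\eqref{eq:norm}. Let $f$ be a random $\|A\|$-Lipschitz function on a set $Z$ of unit vectors, with $\Prob\{f(z)\le c\sqrt n\}\le Ke^{-cn}$ for each $z$. If the Gaussian width of $Z$ is at most a sufficiently small multiple of $\sqrt n$, then by Sudakov's minoration $Z$ has a $c/(2R_0)$-net of size $e^{cn/2}$. Hence $\inf_Zf>1$ outside an event of exponentially small probability.

For $k\le\beta n$ and any $t>0$, the set $\{z\in S^{k-1}:\|z\|_1\le2\alpha\sqrt n\}$ has width at most
$2\alpha t\sqrt n+(k\,\E[g_1^2;|g_1|>t])^{1/2}$. This is an arbitrarily small multiple of $\sqrt n$ for suitable $t$ and $\alpha$. By Bernstein's inequality, the preceding observation applies to $f(x)=\|Ax\|$, which settles the claim on $x$. It also shows that no $x$ as in the statement exists if $C\cap S^{m-1}$ has width at most $c\sqrt n$. Otherwise $m\ge c^2n$ and Lemma~\ref{lem:fixed} applies, so we can use the observation for $f(y)=\|\Pi_C(-A^Ty)\|$.
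\end{proof}

\begin{definition}
A unit vector $x\in\R^k$, $k\le\beta n$, is \emph{spread} if $\|x\|_1\ge\alpha\sqrt n$. A coordinate $x_j$ is \emph{regular} if $1/R\le\sqrt n\,|x_j|\le R$.
\end{definition}

Here $R\ge8R_0^2$ is a constant so large that every spread vector has at least $n/R$ regular coordinates. Such a constant exists, since the irregular coordinates contribute at most $(\beta+1)\sqrt n/R$ to $\|x\|_1$, and any $k'$ coordinates contribute at most $\sqrt{k'}$.

\subsection{A saddle point problem}
Let $0<\e\le1/n$. For $M\in\R^{n\times m}$ and $b=(b_1,b_2)\in\R^m\times\R^n$, the strictly convex--concave function
\[
 (x,y)\mapsto\ip{Mx}y+\tfrac\e2\big(\|x\|^2-\|y\|^2\big)-\ip{b_1}x+\ip{b_2}y
\]
has a unique saddle point on $\mathcal K:=(C\cap B^m)\times B^n$. It is the point $z=(x,y)$ at which $b-\e z-(M^Ty,-Mx)$ is an outer normal vector of $\mathcal K$. For $p=(p_1,p_2)\in\R^N$ we always write $z=(x,y):=\Pi_{\mathcal K}(p)$, and we define
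\begin{equation}\label{eq:F}
 F_M(p):=\sqrt n\,(p-z)+\e z+(M^Ty,-Mx).
\end{equation}
Then $F_M$ is a Lipschitz bijection of $\R^N$, and $F_M^{-1}(b)$ projects to the saddle point. Explicitly, there are $\mu_1,\mu_2\ge\e$ with
\begin{equation}\label{eq:kkt}
 b_1-M^Ty-\mu_1x\in C^\circ\cap x^\perp,\qquad Mx+b_2=\mu_2y,
\end{equation}
where $\mu_1=\e$ if $\|x\|<1$, and $\mu_2=\e$ if $\|y\|<1$. If $x$ and $y$ are unit vectors, then
\begin{equation}\label{eq:mu}
 \mu_1+\mu_2=\ip{b_1}x+\ip{b_2}y,\qquad \mu_2=\e+\sqrt n\,(\|p_2\|-1).
\end{equation}

\begin{definition}
A point $p$ is \emph{admissible} if $\|x\|=\|y\|=1$ and
\[ \|x\|_1,\|y\|_1\ge2\alpha\sqrt n,\qquad\|p_1-x\|\le2R_0,\qquad\|p_2\|\le1+n^{-1/2}. \]
\end{definition}

Admissibility does not involve $M$ or $b$. We choose $b$ at random, independently of $A$, as
\begin{equation}\label{eq:tilt}
 b:=5\e v,\qquad v=(v_1,v_2):=\mathsf r+g/\sqrt N .
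\end{equation}
With probability at least $1-e^{-n}$ we have $\|g\|\le N$, and then
\begin{equation}\label{eq:bsmall}
 \|v\|\le2\sqrt N,\qquad\|b\|\le K/\sqrt n .
\end{equation}

\begin{lemma}\label{lem:detect}
Fix a matrix $A$ that satisfies the conclusion of Lemma~\ref{lem:spread} and has $\rho(A)\le\e$. Then $F_A^{-1}(b)$ is admissible with probability at least $1/200$.
\end{lemma}

\begin{proof}
Let $x^0,y^0$ attain $\sigma(A)$ and $\sigma^*(A)$. By symmetry and the Paley--Zygmund inequality, the independent events $\ip{v_1}{x^0}\ge1/2$ and $\ip{v_2}{y^0}\ge1/2$ each have probability at least $3/32$. Assume that both occur and that~\eqref{eq:bsmall} holds. If $\|x\|<1$ or $\|y\|<1$, then~\eqref{eq:kkt} gives, respectively,
\[
 \ip{b_1}{x^0}\le\ip y{Ax^0}+\e\le2\e
 \qquad\text{or}\qquad
 \ip{b_2}{y^0}\le\e+\ip{-A^Ty^0}x\le2\e .
\]
Both are impossible, so $x$ and $y$ are unit vectors. By~\eqref{eq:mu}, $\mu_1+\mu_2\le K/\sqrt n$. By~\eqref{eq:kkt}, $\|Ax\|\le1$ and $\dist(-A^Ty,C^\circ)\le1$, so Lemma~\ref{lem:spread} gives the $\ell_1$ bounds. The last two conditions follow from~\eqref{eq:F} and~\eqref{eq:mu}.
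\end{proof}

\section{A Littlewood--Offord inequality for support functions}\label{sec:LO}

For a spread vector $x$ and a vector $X$ of independent copies of $a$, the sum $\ip xX$ lies in a given interval of length $t$ with probability $O(t+n^{-1/2})$. In this section we show that, near the origin, the same holds for a supremum of arbitrarily many such sums. This proves Theorem~\ref{thm:main} for $\e\ge1/n$.

\subsection{The inequality}

\begin{proposition}\label{prop:LO}
Let $k\le\beta n$ and $L\ge1$. Let $Q$ be a nonempty set of pairs $(x,u)$, with $x\in S^{k-1}$ spread and $|u|\le L$. Put
\[
 h(X):=\sup_{(x,u)\in Q}\big(\ip xX+u\big),\qquad w:=1+\E\sup_{(x,u)\in Q}|\ip x{\mathsf r}| .
\]
If the coordinates of $X$ are independent copies of $a$, then for $0\le t\le L$,
\[
 \Prob\{|h(X)|\le t\}\le K\,(t+n^{-1/2})\,e^{-cw^2},
\]
where the constants may also depend on $L$.
\end{proposition}

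\begin{proof}
We may assume that $Q$ is compact. Remove from the law of $a$ a small upper and a small lower quantile with opposite first moments. On a suitable probability space this gives an event of probability at least $1-\alpha^2/(8\beta)$, conditional on which $a$ is bounded, centered and not constant. Let $I$ be the set of indices $j$ for which this event occurs for $X_j$. Write $X=X'+X''$, with $X'$ supported on $I$ and $X''$ on $I^c$. Given $I$, these vectors are independent, centered and subgaussian.

(1) \emph{The lower tail.} Let $h:=h(X)$ and $h_0:=\max_Q\ip x{X'}$, attained at $x^*$. The variable $Z:=\ip{x^*}{X''}$ is subgaussian given $(I,X')$, and $h\ge h_0+Z-L$. The coordinates of $X'$ are i.i.d., centered and not constant. They therefore dominate a fixed multiple of a random sign in the convex order, as one sees by conditioning on the event $X'_j>0$. Hence
\[ \E h_0\ge c\,\E\max_Q\ip x{\mathsf r}\ge c\,(w-2)/2 . \]
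Talagrand's inequality for convex Lipschitz functions of bounded independent variables gives $\Prob\{|h_0-\E h_0|\ge s\}\le Ke^{-cs^2}$. For any constant $L'$, the event $h\le L'$ forces $h_0\le L'+L+|Z|$. It follows that
\begin{equation}\label{eq:lower}
 \E\big[(1+(h_0)_+)\,1\{h\le L'\}\big]\le Ke^{-cw^2}.
\end{equation}

(2) \emph{Resampling.} The event $|I^c|>\alpha^2n/4$ has probability at most $e^{-cn}$. Since $w\le1+\sqrt k$, we may discard it, and we restrict all expectations below to its complement. For $j\in I$, replace $X_j$ by an independent sample $\tilde X_j$ from the bounded conditional law, and call the new value of the supremum $h_j$. Given $I$, the pair $(h,h_j)$ is exchangeable. So for bounded $\psi$,
\[
 \mathcal E(\psi):=\E\sum_{j\in I}\big(\psi(h_j)-\psi(h)\big)(h_j-h)=-2\,\E\sum_{j\in I}\psi(h)(h_j-h).
\]
Let $x$ belong to a pair attaining $h$, put $\Delta_j:=x_j(\tilde X_j-X_j)$, and let $\tilde\E$ average over the new samples. Then
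\begin{equation}\label{eq:drift}
 h_j-h\ge\Delta_j,\qquad|\Delta_j|\le K|x_j|,\qquad\sum_{j\in I}\tilde\E\Delta_j=-\ip x{X'}\ge-h_0 .
\end{equation}
Fix $s$ with $|s|\le L+1$. Let $\psi_1:=1_{(s,\infty)}$ and $\psi_2(\cdot):=\min\{1,(\cdot-s)_+\}$. The difference $\psi_1-\psi_2$ has values in $[0,1]$ and vanishes above $s+1$. By~\eqref{eq:drift} and~\eqref{eq:lower}, $\mathcal E(\psi_1-\psi_2)\le Ke^{-cw^2}$. By exchangeability and~\eqref{eq:drift},
\[
 \mathcal E(\psi_2)\le2\,\E\sum_{j\in I}(h-h_j)_+^2\,1\{h_j\le s+1\}\le K\,\Prob\{h\le s+K\}\le Ke^{-cw^2}.
\]
Thus $\mathcal E(\psi_1)\le Ke^{-cw^2}$.

(3) \emph{Crossings.} For any $t_0>0$,
\[
 \mathcal E(\psi_1)=2\,\E\sum_{j\in I}(h_j-h)\,1\{h\le s<h_j\}
 \ge2\,\E\Big[1\{s-t_0<h\le s\}\sum_{j\in I}\tilde\E(\Delta_j-t_0)_+\Big].
\]
We have $\tilde\E|\Delta_j|\ge c|x_j|$ and $\sum_{j\in I}|x_j|\ge\alpha\sqrt n-|I^c|^{1/2}\ge\alpha\sqrt n/2$. Since $2(\Delta_j)_+=|\Delta_j|+\Delta_j$, the inner sum is at least $c\sqrt n-h_0/2-kt_0$. Take for $t_0$ a small constant multiple of $n^{-1/2}$. By~\eqref{eq:lower}, the event $s-t_0<h\le s$ has probability at most $Kn^{-1/2}e^{-cw^2}$. Covering $[-t,t]$ by such intervals finishes the proof.
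\end{proof}

\subsection{The coarse scale}

\begin{corollary}\label{cor:coarse}
Inequality~\eqref{eq:main} holds for $\e\ge1/n$.
\end{corollary}

\begin{proof}
We may assume $\e\le n^{-1/2}$. Let $A_i$ be the $i$th row of $A$, and let $Q_i$ be the set of spread $x\in C$ with $\sum_{i'\ne i}\ip{A_{i'}}x^2\le\e^2$. This set is independent of $A_i$. Suppose that $\rho(A)\le\e$ and that the conclusion of Lemma~\ref{lem:spread} holds, and let $x^0,y^0$ attain $\sigma(A),\sigma^*(A)$. For $x\in Q_i$ we have $\ip{y^0}{Ax}\ge-\e$, hence $y^0_i\ip{A_i}x\ge-2\e$. Moreover $x^0\in Q_i$ and $|\ip{A_i}{x^0}|\le\e$. So whenever $y_i^0$ is regular, $Q_i$ is nonempty and
\[ \Big|\sup_{x\in Q_i}\ip{\pm x}{A_i}\Big|\le2R\sqrt n\,\e \]
for one of the two signs. This happens for at least $n/R$ indices. For each index it has probability at most $K\sqrt n\,\e$ by Proposition~\ref{prop:LO}, and Markov's inequality gives the claim.
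\end{proof}

\section{Fourier integrals over matrices of rank two}\label{sec:fourier}

The characteristic function of $(Ax,A^Ty)$ at $(\xi,\zeta)\in\R^n\times\R^m$ is that of $A$ at
\[ \Theta:=\xi x^T+y\zeta^T . \]
Section~\ref{sec:aper} defines what we mean by absence of arithmetic structure. Section~\ref{sec:int} bounds the integral of the characteristic function, and Section~\ref{sec:high} shows that frequencies with many large diagonal entries are negligible.

\subsection{Aperiodic vectors}\label{sec:aper}
Let $\bar a$ be the difference of two independent copies of $a$, replaced by zero unless its modulus lies in $[1,U]$. We fix $U\ge1$ so that $\bar a$ is not almost surely zero. Put
\[ q(t):=\tfrac1{40}\,\E[1-\cos(2\pi t\bar a)], \]
and let $q$ of a vector or matrix be the sum over its entries. Then $\sqrt q$ is even and subadditive, being a multiple of the $L^2$ norm of $(1-e^{2\pi i\bar av_j})_j$. For $t\in\R$ and $v\in\R^k$ we have
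\begin{equation}\label{eq:q}
 1-|\E e^{2\pi ita}|^2\ge8q(t),\qquad
 c\min_{1\le u\le U}\dist(uv,\Z^k)^2\le q(v)\le\sum_j\min\{v_j^2,1\}.
\end{equation}
In particular $\sqrt q$ is $1$-Lipschitz. Fix $c_*\in(0,1)$ such that $q(tx_j)\ge c_*Rt^2/n$ whenever $x_j$ is regular and $|t|\le c_*\sqrt n$.

Let $\kappa\in(0,1)$ be a parameter, to be chosen in Section~\ref{sec:arith}. We consider scales $1\le\lambda\le\Lambda\le e^{\gamma n}$, where $\gamma>0$ is small and $n$ is large in terms of $\kappa$. \emph{Until $\kappa$ is chosen, the constants $c,K$ do not depend on it.}

\begin{definition}
A spread vector $x$ is \emph{$\Lambda$-aperiodic} if $q(tx)\ge\kappa n$ for $c_*\sqrt n\le t\le\Lambda$.
\end{definition}

Such a vector satisfies $q(tx)\ge\min\{c_*t^2,\kappa n\}$ for all $|t|\le\Lambda$. In any dimension we write $\omega(d\xi):=e^{-\pi\|\xi\|^2/\lambda^2}d\xi$, and $\nu$ denotes the uniform probability measure on $S^{n-1}$.

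\begin{lemma}\label{lem:line}
Fix $\vartheta\in(0,1]$, and let $\gamma\le\vartheta^2\kappa/4$. If $q(tx)\ge\vartheta\min\{c_*t^2,\kappa n\}$ for $|t|\le\lambda$, then
$\int_\R e^{-\vartheta q(v+tx)}\,\omega(dt)\le K/\vartheta$ for every $v$.
\end{lemma}

\begin{proof}
Let $t_0$ minimize $q(v+tx)$ on a closed interval of length $\lambda$. On this interval $q((t-t_0)x)\le4q(v+tx)$, so the Lebesgue integral over it is at most
\[ \int_{-\lambda}^\lambda e^{-\vartheta q(tx)/4}dt\le K/\vartheta+2\lambda e^{-\vartheta^2\kappa n/4}. \]
Now sum over the intervals $[j\lambda,(j+1)\lambda]$, with their Gaussian weights.
\end{proof}

\subsection{The integral of the characteristic function}\label{sec:int}
The function $f(v):=\prod_j(1-q(v_j)/2)$ on $\R^d$ satisfies $e^{-q}\le f\le e^{-q/2}$. It equals $\E e^{2\pi i\ip Xv}$ for a vector $X$ with i.i.d.\ symmetric coordinates bounded by $U$. For $x\in B^d$ put
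\begin{equation}\label{eq:phi}
 \phi(v):=\int_\R f(v+tx)\,\omega(dt)
 =\E\big[\lambda e^{-\pi\lambda^2\ip Xx^2}e^{2\pi i\ip Xv}\big]
 =\phi(0)\,\E e^{2\pi i\ip{\tilde X}v},
\end{equation}
where the law of $\tilde X$ is that of $X$ reweighted by $e^{-\pi\lambda^2\ip Xx^2}$. Note that $\phi\ge0$, and that $\phi(0)\ge e^{-\pi}$ because $f(tx)\ge1/2$ for $|t|\le1$. Let $H$ be a matrix whose $\lfloor n/2\rfloor$ rows are independent copies of $\tilde X$. The proof of the next lemma is given in Appendix~\ref{app}.

\begin{lemma}\label{lem:det}
There is a constant $\theta\in(0,1)$ such that, if $d\le2\theta\beta n$ and $q(tx)\ge\frac\theta4\min\{c_*t^2,\kappa n\}$ for $|t|\le\lambda$, then
$\E\det(\lambda^{-2}I+H^TH/n)^{-1/2}\le K^n$.
\end{lemma}

\begin{lemma}\label{lem:slice}
Let $x\in S^{m-1}$ be $\Lambda$-aperiodic. There is a set $J$ of coordinates with
\begin{equation}\label{eq:J}
 q(tx_J)\ge\tfrac\theta4\min\{c_*t^2,\kappa n\}\qquad(|t|\le\Lambda)
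\end{equation}
and with the following property. If $Y(\zeta_J)\subseteq S^{n-1}$ is a Borel family of sets of $\lambda$-aperiodic vectors, each of measure at most $\vartheta$, then
\[
 \iiint1\{y\in Y(\zeta_J)\}\,e^{-q(\Theta)}\,\omega(d\xi)\,\omega(d\zeta)\,\nu(dy)\le K^n\sqrt\vartheta .
\]
\end{lemma}

\begin{proof}
Put each index in $J$ independently with probability $\theta$. By Chernoff's bound, the following hold simultaneously with positive probability: $d:=|J|\le2\theta\beta n$; the set $J$ contains at least $\theta n/(2R)$ regular coordinates of $x$; and $q(tx_J)\ge\theta\kappa n/2$ at each of the at most $e^{\gamma n}$ points $t\le\Lambda$ of the form $c_*\sqrt n+j$, $j=0,1,\dots$. As $\sqrt q$ is $1$-Lipschitz, this gives~\eqref{eq:J}.

The $j$th column of $\Theta$ is $x_j\xi+\zeta_jy$. By Lemma~\ref{lem:line}, integrating out the $\zeta_j$ with $j\notin J$ costs a factor $K^n$. The $i$th row of the remaining block is $\xi_ix_J+y_i\zeta_J$. So the integral over $\xi$ is at most $\prod_i\phi(y_i\zeta_J)$, with $\phi$ formed from $x_J$. Lemma~\ref{lem:line} also gives $\phi\le K$.

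Let $s\in\R^n$ be a centered Gaussian vector with covariance $(2/n)I$. Its direction is uniform and independent of its norm, which lies in $[1,2]$ with probability at least $1/2$. Substituting $y=s/\|s\|$ and $\zeta_J=\|s\|u$, we bound the triple integral by
\[
 K^n\int_{\R^d}\E\Big[1\big\{s/\|s\|\in Y(\|s\|u)\big\}\prod_i\phi(s_iu)\Big]\,\omega(du).
\]
The indicator has mean at most $\vartheta$. By~\eqref{eq:phi},
\[ \E\phi(s_1u)^2\le K\,\E\phi(s_1u)\le K\,\E e^{-\pi\ip{\tilde X}u^2/n}. \]
The Cauchy--Schwarz inequality therefore gives the bound
\[
 K^n\sqrt\vartheta\int\E e^{-\pi\|Hu\|^2/n}\,\omega(du)=K^n\sqrt\vartheta\;\E\det(\lambda^{-2}I+H^TH/n)^{-1/2},
\]
and Lemma~\ref{lem:det} applies.
\end{proof}

\subsection{Frequencies with many large diagonal entries}\label{sec:high}

\begin{proposition}\label{prop:high}
For every $L\ge1$ there is an integer $\ell=\ell(L,\kappa)$ such that the following holds for large $n$. Let $\Lambda\ge n^2\lambda$. Suppose that $x\in S^{m-1}$ and all elements of the Borel set $Y\subseteq S^{n-1}$ are $\Lambda$-aperiodic, and that their first $\ell$ coordinates are regular. Then
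\[
 \int_Y\iint1\Big\{\min_{i\le\ell}|\Theta_{ii}|\ge1\Big\}\,e^{-2q(\Theta)}\,\omega(d\xi)\,\omega(d\zeta)\,\nu(dy)\le e^{-Ln}.
\]
\end{proposition}

\begin{proof}
(1) \emph{Three negligible regions.} The region $\|(\xi,\zeta)\|>n\lambda$ contributes at most $(\sqrt2\lambda)^Ne^{-\pi n^2/2}\le e^{-n^2}$. By Lemma~\ref{lem:slice}, the region $q(\Theta)>L'n$ contributes at most $e^{-L'n}K^n$. This is below $e^{-2Ln}$ for a suitable constant $L'$. With $J$ as in that lemma, consider the compact set
\[
 G=G(\zeta_J):=\big\{s:\ |s|\le2/\sqrt n,\ \ q(tx_J+s\zeta_J)\le4L'\text{ for some }|t|\le n\lambda\big\}.
\]
Outside the two regions, at least half of the coordinates of $y$ lie in $G$, by Markov's inequality applied to the $y_i^2$ and to the rows of $\Theta$. Under $\nu$, any $k=\lceil n/2\rceil$ coordinates have a joint density bounded by $n^{k/2}$. So if $G$ has length $|G|\le\vartheta/\sqrt n$, these $y$ form a set of measure at most $2^n\vartheta^{n/2}$. By Lemma~\ref{lem:slice}, this third region contributes at most $K^n\vartheta^{n/4}$, which is below $e^{-2Ln}$ for a suitable constant $\vartheta\in(0,1)$.

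It remains to show that the number of $i\le\ell$ with $|\Theta_{ii}|\ge1$ is $O(1)$ whenever
\[ \|(\xi,\zeta)\|\le n\lambda,\qquad q(\Theta)\le L'n,\qquad|G|>\vartheta/\sqrt n . \]
Here and below the implied constants depend on $L',\vartheta,\kappa$, but not on $n$ or $\ell$.

(2) \emph{Sums of elements of $G$.} Put $s_0:=n^{-1/2}$ and $G':=G-G$. The number $s_1:=\max G'$ lies in $[\vartheta s_0,4s_0]$, and the image of $G'$ in the circle $\R/s_1\Z$ has relative measure at least $\vartheta/8$. For compact subsets of a circle of measure one, the measure of a sumset is at least the minimum of $1$ and the sum of the measures~\cite{Kne56}. So the $\lceil8/\vartheta\rceil$-fold sum of $G'$ covers the circle. Since $\pm s_1\in G'$, every $s\in[0,s_0]$ is a sum of $O(1)$ elements of $G\cup(-G)$. By subadditivity of $\sqrt q$, there are numbers $t(s)=O(n\lambda)$ with
\begin{equation}\label{eq:ts}
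 q\big(t(s)x_J+s\zeta_J\big)=O(1)\qquad(0\le s\le s_0).
\end{equation}

(3) \emph{The function $t$ is almost linear.} For $s,s'\ge0$ with $s+s'\le s_0$, the number $\Delta:=t(s+s')-t(s)-t(s')$ satisfies $|\Delta|\le\Lambda$ and $q(\Delta x_J)=O(1)$. By~\eqref{eq:J}, $|\Delta|\le\Delta_0$ for some $\Delta_0=O(1)$. Let $\tau:=-t(s_0)/s_0$ and $e(s):=t(s)+\tau s$. Then $e$ is bounded and $e(s_0)=0$. We have
\[
 |e(s)|\le\tfrac12\big(|e(2s)|+\Delta_0\big)\quad(s\le s_0/2),\qquad
 |e(s)|\le|e(s_0-s)|+\Delta_0\quad(s\ge s_0/2).
\]
Taking suprema gives $|e|\le3\Delta_0$.

(4) \emph{Counting large entries.} Put $\xi':=\xi+\tau y$ and $\zeta':=\zeta-\tau x$. Then $\Theta=\xi'x^T+y\zeta'^T$, and all coordinates of $\xi'$ and $\zeta'$ are $O(n^{3/2}\lambda)$, hence at most $\Lambda$ in modulus. By~\eqref{eq:ts} and step (3), $q(s\zeta'_J)=O(1)$ for $|s|\le s_0$. By subadditivity, $q(y_i\zeta'_J)=O(1+ny_i^2)$. Since $q(\Theta)=O(n)$, we get $\sum_iq(\xi'_ix_J)=O(n)$, and~\eqref{eq:J} yields
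\[ \sum_i\min\{\xi_i'^2,n\}=O(n). \]
By~\eqref{eq:q} this implies $q(\xi'x^T)=O(n)$, and hence $q(y\zeta'^T)=O(n)$. As $y$ is $\Lambda$-aperiodic, $\sum_j\min\{\zeta_j'^2,n\}=O(n)$ as well. Finally, $|\Theta_{ii}|\le R(|\xi'_i|+|\zeta'_i|)/\sqrt n$ for $i\le\ell$. Thus $\sum_{i\le\ell}\min\{\Theta_{ii}^2,1\}=O(1)$, as required.
\end{proof}

\section{Arithmetic structure of saddle points}\label{sec:arith}

When $m\ge2n$, the kernel of a sign matrix contains many short integer vectors. So, unlike in~\cite{RV08}, the equation $Ax\approx0$ alone does not force $x$ to be aperiodic. We use the primal and the dual equations together.

\begin{proposition}\label{prop:arith}
There are constants $\kappa,\gamma>0$ such that for every $\e\in(0,1/n]$ and every fixed $b\in\R^N$ the following event has probability at most $e^{-n}$: we have $\|A\|\le R_0\sqrt n$, the point $p=F_A^{-1}(b)$ is admissible, and $x$ or $y$ is not $e^{\gamma n}$-aperiodic.
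\end{proposition}

\begin{proof}
Let $D(x):=\inf\{t\ge c_*\sqrt n:q(tx)\le4\kappa n\}$. On the event in question,
\[ T\le\min\{D(x),D(y)\}<2T \]
for one of the at most $n$ values $T=2^jc_*\sqrt n\le e^{\gamma n}$, $j\ge0$. Fix $T$, and put
\[ r_0:=\alpha c_*\sqrt n/T\le\alpha,\qquad r_1:=\sqrt\kappa\,r_0,\qquad\lambda:=1/r_1<T . \]
Then $x$ is $\lambda$-aperiodic. So is every unit vector $y'$ with $\|y'-y\|\le r_0$. Indeed, $y'$ is spread, and $\sqrt{q(ty')}\ge2\sqrt{\kappa n}-\kappa^{-1/2}\ge\sqrt{\kappa n}$ for $c_*\sqrt n\le t\le\lambda$.

(1) \emph{Structured vectors.} Call a unit vector $u\in\R^k$, $k\le\beta n$, structured if $T\le D(u)<2T$. By~\eqref{eq:q}, such a vector lies within distance $Kr_1$ of $t^{-1}\Z^k$ for some integer $t\in[T,3UT]$. Since $tr_0\le K\sqrt n$ and $T\le e^n$, a ball of radius $Kr_0$ contains at most $K^n$ points of all these lattices together. Therefore the structured vectors in any ball of radius $r_0$ can be covered by $K^n$ sets of diameter $r_1$.

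(2) \emph{Cells.} Consider all admissible points with $\min\{D(x),D(y)\}\in[T,2T)$. For them $\|p_1\|\le K$, and the number $\mu_2$ defined by the second identity in~\eqref{eq:mu} lies in $[0,2]$. We treat separately the points where $x$ is structured, for which we put $r_2:=r_0$, and the points where $y$ is structured, for which we put $r_2:=r_1$.

In either case the points can be divided into $K^nr_2^{-m}$ cells, on each of which $p_1$ varies by at most $r_2$, while $x$ and $\mu_2$ vary by at most $r_1$. This uses that $p_1\mapsto x$ is $1$-Lipschitz, that $1/r_1\le e^n$, and in the first case step (1). Let $Y$ be the open $r_2$-neighborhood, in $S^{n-1}$, of the set of all $y$ that occur. In the second case, step (1) gives $\nu(Y)\le K^nr_0^{-n}r_1^{n-1}\le K^n\kappa^{n/2}$. So in both cases
\begin{equation}\label{eq:gain}
 (r_1/r_2)^n\sqrt{\nu(Y)}\le K^n\kappa^{n/4}.
\end{equation}

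(3) \emph{The probability of a cell.} Fix a point of the cell, with data $\bar p_1,\bar x,\bar\mu_2$. Suppose that $\|A\|\le R_0\sqrt n$ and that $F_A^{-1}(b)$ lies in the cell. By~\eqref{eq:F}, \eqref{eq:kkt} and $r_0\le r_1\sqrt n$, every unit vector $y'$ with $\|y'-y\|<r_2$ satisfies
\begin{equation}\label{eq:approx}
\begin{split}
 \|A\bar x+b_2-\bar\mu_2y'\|&\le Kr_1\sqrt n,\\
 \|A^Ty'+\sqrt n(\bar p_1-\bar x)+\e\bar x-b_1\|&\le Kr_2\sqrt n .
\end{split}
\end{equation}
These $y'$ lie in $Y$ and form a set of measure at least $(r_2/K)^n$. For fixed $y'$, bound the indicator of~\eqref{eq:approx} by $K^n$ times a product of Gaussian functions of widths $r_1$ and $r_2$. By Fourier inversion and~\eqref{eq:q}, its probability is at most
\[ K^nr_1^nr_2^m\iint e^{-q(\xi\bar x^T+y'\zeta^T)}\,\omega(d\xi)\,\omega(d\zeta). \]
Integrating over $y'\in Y$ and using Lemma~\ref{lem:slice}, we find that the cell has probability at most $K^nr_2^{-n}r_1^nr_2^m\sqrt{\nu(Y)}$.

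By~\eqref{eq:gain}, the sum over all cells and all $T$ is at most $K^n\kappa^{n/4}$. Since $K$ does not depend on $\kappa$, we can choose $\kappa$ to make this at most $e^{-n}$.
\end{proof}

From now on $\kappa$ and $\gamma$ are fixed, and \emph{aperiodic} means $e^{\gamma n}$-aperiodic.

\section{Smoothing a bounded number of entries}\label{sec:smooth}

We now combine the preceding results. Let $e^{-\gamma n/2}\le\e\le1/n$. For a constant $\ell$, let $\X$ be the set of admissible $p$ such that
\begin{itemize}
\item $x$ and $y$ are aperiodic;
\item $x_1,\dots,x_\ell,x_m$ and $y_1,\dots,y_\ell,y_n$ are regular;
\item $|(p_1-x)_m|\le R/\sqrt n$.
\end{itemize}
If there are admissible points at all, then $m\ge n/R>\ell$. With $b$ as in~\eqref{eq:tilt}, define
\[ \Phi(M):=\Prob_b\{F_M^{-1}(b)\in\X\}. \]
Fix an even real Schwartz function $\chi$ whose Fourier transform equals $1$ on $[-1,1]$. Denoting the matrix units by $E_{ij}$, put
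\[ (T_i\Phi)(M):=\int_\R\Phi(M+sE_{ii})\,\chi(s)\,ds . \]

\subsection{The smoothing principle}

\begin{proposition}\label{prop:smooth}
If $\ell$ is a sufficiently large constant, then
\[ \big|\E\big[(1-T_1)\cdots(1-T_\ell)\Phi(A)\big]\big|\le e^{-n}. \]
\end{proposition}

\begin{proof}
(1) \emph{A degree formula.} The map $\Pi_{\mathcal K}$ is the gradient of a convex function and is $1$-Lipschitz. At almost every $p$ its derivative $P$ is therefore symmetric, with $0\preceq P\preceq I$. We have
\[ F_M'(p)=\sqrt n\,(I-P)+(\e I+S)P, \]
where $S$ is the skew-symmetric matrix of the map $(x,y)\mapsto(M^Ty,-Mx)$. If $P$ is invertible, then $F'_M(p)P^{-1}$ has positive definite symmetric part, and hence positive determinant. By continuity in $P$, the Jacobian $J_p(M):=\det F'_M(p)$ is always nonnegative. It is a polynomial in $M$, of degree at most $N$ in total and at most $2$ in each entry, and $J_p(M)\le(2\sqrt n+\|M\|)^N$.

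Given $\mathsf r$, the vector $b$ is Gaussian with covariance $(25\e^2/N)I$. Put $\lambda:=\sqrt N/(5\e\sqrt{2\pi})$, so that $\lambda\ge1$ and $n^2\lambda\le e^{\gamma n}$. Since $F_M$ is a Lipschitz bijection, the change of variables $b=F_M(p)$ and Fourier inversion of the density of $b$ give
\begin{equation}\label{eq:degree}
 \Phi(M)=\int_\X\iint u(p,\xi,\zeta)\,J_p(M)\,e_\Theta(M)\,\omega(d\xi)\,\omega(d\zeta)\,dp .
\end{equation}
Here $e_\Theta(M):=e^{2\pi i\ip\Theta M}$, and the factor $u$ has modulus at most one and does not depend on $M$.

(2) \emph{The effect of smoothing.} We have $\prod_{i\le\ell}(1-T_i)(J_pe_\Theta)=J_{p,\Theta}\,e_\Theta$ for a polynomial $J_{p,\Theta}$ of degree at most $N$. If $|t|<1$, then $\int s^je^{2\pi ist}\chi(s)\,ds$ equals $1$ for $j=0$ and vanishes for $j\ge1$. Hence $J_{p,\Theta}=0$ unless $|\Theta_{ii}|\ge1$ for all $i\le\ell$. Lagrange interpolation at $\{0,\pm1\}^\ell$ gives
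\[ \Big|J_p\Big(M+\sum_{i\le\ell}s_iE_{ii}\Big)\Big|\le K^\ell\,(3\sqrt n+\|M\|)^N\prod_{i\le\ell}(1+s_i^2). \]
By~\eqref{eq:norm}, $\|J_{p,\Theta}(A)\|_{L^2}\le(K\sqrt n)^N$, where $K$ does not depend on $\ell$ once $n\ge\ell$.

(3) \emph{Taking expectations.} Put $\varphi_{ij}:=\E e^{2\pi i\Theta_{ij}a}$. Write each factor of $e_\Theta(A)$ as its mean $\varphi_{ij}$ plus a centered variable, and expand the product. The terms are orthogonal, and those with more than $N$ centered factors are orthogonal to every polynomial of degree at most $N$. The sum of the other terms has squared norm at most
\[
 2^N\prod_{i,j}\Big(|\varphi_{ij}|^2+\tfrac12\big(1-|\varphi_{ij}|^2\big)\Big)\le2^Ne^{-4q(\Theta)},
\]
by~\eqref{eq:q}. The Cauchy--Schwarz inequality gives
\[ |\E[J_{p,\Theta}(A)e_\Theta(A)]|\le(K\sqrt n)^Ne^{-2q(\Theta)}. \]
On $\X$ we have $\|p_1\|\le K$, $\|p_2\|\le2$ and $y=p_2/\|p_2\|$. The product of these two balls has volume at most $K^nn^{-N/2}$. We use polar coordinates for $p_2$ in~\eqref{eq:degree} and apply Proposition~\ref{prop:high} for each $p_1$. The expectation in the statement is then at most $K^ne^{-Ln}$ in modulus, with $K$ independent of $\ell$. Choose $L:=1+\log K$ and $\ell:=\ell(L,\kappa)$.
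\end{proof}

\subsection{One continuous entry}

\begin{proposition}\label{prop:one}
Let $i\le\ell$, and let $M_0$ be a fixed matrix supported on the first $\ell$ diagonal entries. Then, uniformly in $M_0$,
\[ \int_0^1\E\,\Phi(A+M_0+sE_{ii})\,ds\le K\sqrt n\,\e+e^{-n}. \]
\end{proposition}

\begin{proof}
At the cost of the term $e^{-n}$ we restrict to the event~\eqref{eq:bsmall}. Put $M_s:=A+M_0+sE_{ii}$. We must bound the expected length of the set of $s\in[0,1]$ with $F_{M_s}^{-1}(b)\in\X$. Divide this set into classes, according to the signs of $x_i,y_i,x_m,y_n$ and to the number $V\in\{1,2,4,\dots\}$ with
\[ V\le1+|\ip{v_1}x|+|\ip{v_2}y|<2V . \]
We show that a class has diameter at most $K\e nV$, and that it is nonempty with probability at most $KV^{-2}n^{-1/2}$. Summing over the classes then proves the claim.

By~\eqref{eq:mu} we have $\mu_1+\mu_2\le10\e V$. By~\eqref{eq:kkt}, all unit vectors $x'\in C$ and $y'\in\R^n$ satisfy
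\begin{equation}\label{eq:vi}
 \ip y{M_sx'}\ge\ip{b_1}{x'}-10\e V,\qquad\ip{y'}{M_sx}\le-\ip{b_2}{y'}+10\e V .
\end{equation}

(1) \emph{The diameter.} Let $s,s'$ lie in the same class, with saddle points $(x,y)$ and $(x',y')$. By~\eqref{eq:vi}, $\ip y{M_sx'}\ge-20\e V$ and $\ip y{M_{s'}x'}\le20\e V$. So $(s'-s)y_ix'_i\le40\e V$, and likewise $(s-s')y'_ix_i\le40\e V$. The products $y_ix_i'$ and $y_i'x_i$ have the same sign and modulus at least $1/(R^2n)$. Hence $|s-s'|\le40R^2\e nV$.

(2) \emph{Classes containing a point with $|\ip{v_1}x|\ge|\ip{v_2}y|$.} Let $X$ be the last row of $A$. Let $Q$ be the set of spread $x'\in C$ with $|x'_i|\le R/\sqrt n$ such that, for some $s'\in[0,1]$, the first $n-1$ coordinates of $M_{s'}x'+b_2$ form a vector of norm at most $10\e V$. Then $Q$, $X$ and $v_1$ are independent. On the present event $x\in Q$, so
\[ W:=1+\sup_{x'\in Q}|\ip{v_1}{x'}|\quad\text{satisfies}\quad V/2\le W\le K\sqrt n . \]
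For $x'\in Q$ and the corresponding $s'$, inequality~\eqref{eq:vi} and $\e\le1/n$ give
\[ \ip y{M_{s'}x'+b_2}\ge\ip y{M_sx'}-R^2/n-10\e V\ge-KW/n . \]
The first $n-1$ coordinates contribute at most $10\e V$ to the left-hand side. Since $y_n$ is regular and $\|b_2\|\le K/\sqrt n$, it follows that $-\sgn(y_n)\ip{x'}X\le KW/\sqrt n$. Also $|\ip xX|\le\|b_2\|+\mu_2\le K/\sqrt n$. Therefore $h(X):=\sup_{x'\in Q}\ip{-\sgn(y_n)x'}X$ satisfies
\begin{equation}\label{eq:hW}
 |h(X)|\le KW/\sqrt n,\qquad V/2\le W\le K\sqrt n .
\end{equation}
The sign of $y_n$ is fixed by the class. Condition on $Q$, let $w$ be as in Proposition~\ref{prop:LO}, and apply that proposition for fixed $v_1$. By~\eqref{eq:tilt} and Talagrand's inequality, $\E[W^3\mid Q]\le Kw^3$. So~\eqref{eq:hW} has conditional probability at most
\[
 Kn^{-1/2}e^{-cw^2}\,\E\big[W1\{W\ge V/2\}\mid Q\big]\le Kn^{-1/2}V^{-2}w^3e^{-cw^2}\le Kn^{-1/2}V^{-2}.
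\]

(3) \emph{Classes containing a point with $|\ip{v_1}x|\le|\ip{v_2}y|$.} Let $X$ be the last column of $A$, and let $\hat M_s$ consist of the other columns of $M_s$. Let $Q$ be the set of pairs $(y',u)$, with $y'$ spread, $|y'_i|\le R/\sqrt n$ and $|u|\le R+2$, such that for some $s'\in[0,1]$,
\[ \dist\big(b_1-(\hat M_{s'}^Ty',-u),\,C^\circ\big)\le10\e V . \]
Then $Q$, $X$ and $v_2$ are independent. By~\eqref{eq:F} and the last condition in the definition of $\X$, we have $|\ip yX|\le R+2$. So $(y,-\ip yX)\in Q$ by~\eqref{eq:kkt}, and $W:=1+\sup_Q|\ip{v_2}{y'}|$ again lies between $V/2$ and $K\sqrt n$. For $(y',u)\in Q$, take the inner product of the displayed vector with $x\in C$. Using~\eqref{eq:vi} we obtain
\[
 x_m\big(\ip{y'}X+u\big)\le10\e V-\ip{b_1}x+\ip{y'}{M_{s'}x}\le KW/n .
\]
The left-hand side vanishes at $(y,-\ip yX)$, and $x_m$ is regular. Hence~\eqref{eq:hW} holds for $h(X):=\sup_Q\sgn(x_m)(\ip{y'}X+u)$, and we conclude as in step (2).
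\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Corollary~\ref{cor:coarse} and monotonicity in $\e$, it suffices to treat $e^{-\gamma n/2}\le\e\le1/n$. By Lemmas~\ref{lem:spread} and~\ref{lem:detect} and Proposition~\ref{prop:arith}, with probability at least
\[ \tfrac1{200}\Prob\{\rho(A)\le\e\}-Ke^{-cn} \]
the point $p=F_A^{-1}(b)$ is admissible and $x,y$ are aperiodic. In that case $y$ has at least $n/R$ regular coordinates. Since $\|p_1-x\|\le2R_0$ and $R\ge8R_0^2$, there are also at least $n/(2R)$ indices $j$ for which $x_j$ is regular and $|(p_1-x)_j|\le R/\sqrt n$. A uniformly random relabeling of the coordinates of $\R^m$ and $\R^n$ therefore puts $p$ into $\X$ with probability at least $c$. Relabeling changes neither the law of $(A,b)$ nor any constant. So for some fixed labeling,
\[ \Prob\{\rho(A)\le\e\}\le K\,\E\Phi(A)+Ke^{-cn}. \]
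Expanding the product in Proposition~\ref{prop:smooth} gives
\[
 \E\Phi(A)\le e^{-n}+\sum_{\emptyset\ne I\subseteq\{1,\dots,\ell\}}\Big|\E\Big[\prod_{i\in I}T_i\,\Phi(A)\Big]\Big| .
\]
In each term pick one $i\in I$, split the corresponding integral into unit intervals, and apply Proposition~\ref{prop:one}. Since $\sum_{j\in\Z}\max_{[j,j+1]}|\chi|<\infty$, each term is at most $K(\sqrt n\,\e+e^{-n})$. The number of terms is constant.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ren}]
The tail bound follows from~\eqref{eq:main} and~\eqref{eq:norm}. Take $\Omega:=\{\Ren_C(A)<e^{cN}\}$. The expectation is then at most $\int_0^{cN}\min\{1,KNe^{-s}\}\,ds\le\log N+K$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sdp}]
Represent $X$ by the vector $x\in\R^m$, $m=d(d+1)/2$, with entries $X_{jj}$ and $2X_{jk}$, $j<k$. The constraints become $Ax=0$, with $A$ a uniformly random sign matrix. The cone $C$ is the image of a self-dual cone under a linear map of condition number at most $\sqrt2$. By the Sudakov--Fernique inequality the Gaussian width of its intersection with the unit ball drops by at most this factor; compare~\cite[Sec.~3.5]{AL14}. So $\delta(C)\ge(m-2)/4$, and Theorem~\ref{thm:main} gives $\rho(A)>2^{-N}$ outside a fraction $Ke^{-cN}$ of the inputs.

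For the remaining inputs consider $\min\{\|Ax\|:X\succeq0,\ \tr X=1\}$. If (P) is feasible, this minimum is zero. Otherwise (D) is feasible by separation, so $\sigma(A)=\rho(A)$, and the minimum exceeds $2^{-N}/\sqrt d$. The ellipsoid method~\cite{GLS88} approximates the minimum well enough to tell these cases apart in polynomial time.
\end{proof}

\subsection{Two examples}
Neither the hypothesis on the dimensions nor the centering can simply be dropped.

\begin{example}[very wide matrices]\label{ex:wide}
Let $C=\{x:x_1\ge\sum_{j\ge2}|x_j|\}$, and let $A$ have sign entries. The vector $y=A_{11}e_1$ always solves (D). If $m\ge n2^n$, then with probability tending to one some column $j\ge2$ equals the first, and $x=e_1-e_j$ solves (P). Thus $\Prob\{A\in\Sigma\}\to1$.
\end{example}

\begin{example}[shifted matrices]
Let $C=\R^m_+$, with $m$ a large constant multiple of $n$, and add $1$ to each entry in the first row of a random sign matrix. Then $y=e_1$ solves (D). With probability tending to one, the first row has at least $m/3$ zeros. By~\eqref{eq:wide} and separation, the other rows then have a nonzero nonnegative kernel vector supported on these columns, again with probability tending to one. So $\Prob\{A\in\Sigma\}\to1$. The smoothed analysis under discrete noise that Tao and Vu~\cite{TV10} give for square matrices thus has no direct analogue, even for linear programming.
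\end{example}

\section{Conclusion}

Theorem~\ref{thm:main} shows that the tube estimates needed for an average-case analysis of conic optimization do not depend on rotation invariance or on the existence of a density. Three problems are left open.

\textbf{Two cones.} The biconic problem of~\cite{AL14} also restricts $y$ to a cone $D$. Our proof covers only $D=\R^n$, because Lemma~\ref{lem:slice} averages over the whole sphere. Does~\eqref{eq:main} hold whenever $\delta(C)$ and $\delta(D)$ are proportional to $N$?

\textbf{Narrow cones.} Descent cones for very sparse signals have $\delta(C)=o(m)$, and their critical formats are not covered by the theorem. Is there a bound of the form $m^{O(1)}(\e+e^{-cn})$ for all cones? This would be consistent with Example~\ref{ex:wide}.

\textbf{The exponential rate.} A square sign matrix is singular with probability $(1/2+o(1))^n$~\cite{Tik20}. What is the rate at which $\Prob\{A\in\Sigma\}$ decays for the semidefinite cone at its threshold?

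\appendix

\section{A negative moment of a determinant}\label{app}

This appendix contains the proof of Lemma~\ref{lem:det}. We track the dependence on $\theta$, which is chosen along the way.

\begin{proof}[Proof of Lemma~\ref{lem:det}]
Let $\mathcal W_k$ be the set of $d\times k$ matrices, $k\le d$, whose singular values all lie in $[1/2,3/2]$.

(1) \emph{One row.} Let $W\in\mathcal W_k$ have rows $W_j$, and let $u\in\R^k$ have density $e^{-\pi\|u\|^2}$. For every $v\in\R^d$,
\begin{align*}
 \E q(v+Wu)&=\tfrac1{40}\sum_j\E\Big[\big(1-e^{-\pi\bar a^2\|W_j\|^2}\big)+e^{-\pi\bar a^2\|W_j\|^2}\big(1-\cos(2\pi\bar av_j)\big)\Big]\\
 &\ge c\,(k+q(v)),
\end{align*}
because $|\bar a|\le U$, $\|W_j\|\le3/2$ and $\sum_j\|W_j\|^2\ge k/4$. The function $u\mapsto\sqrt{q(v+Wu)}$ is $3/2$-Lipschitz. So its mean $\mu$ satisfies $\mu^2\ge c(k+q(v))-K$, and the function is below $\mu/2$ with probability at most $e^{-c\mu^2}$. Since $f\le e^{-q/2}$, we get
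\[ \E f(v+Wu)\le Ke^{-c_0(k+q(v))}, \]
where $c_0\in(0,1)$ depends only on the law of $a$. Put $v=tx$ and integrate against $\omega(dt)$. By~\eqref{eq:phi} and Lemma~\ref{lem:line},
\begin{equation}\label{eq:cond}
 \E e^{-\pi\|W^T\tilde X\|^2}=\frac{\E\phi(Wu)}{\phi(0)}\le K_\theta\,e^{-c_0k}.
\end{equation}
Hence there is $k_0=k_0(\theta)$ such that for $k\ge k_0$, $W\in\mathcal W_k$ and $\eta>0$,
\begin{equation}\label{eq:HW}
 \Prob\big\{\|HW\|_F\le3U\eta\sqrt{nk}\big\}\le\exp\big((9\pi U^2\eta^2-c_0/5)\,nk\big).
\end{equation}
Fix $\eta\le1/16$ with $9\pi U^2\eta^2\le c_0/20$. Then fix $\theta$ with $\theta\beta\log(4e/\eta^2)\le c_0/20$.

(2) \emph{Small singular values.} Let $k(H)$ be the number of eigenvalues of $H^TH$ that are at most $\eta^2n$. If $k(H)\ge k$, there is a $d\times k$ matrix $W_0$ with orthonormal columns and $\|HW_0\|_F\le\eta\sqrt{nk}$. Let $W:=W_0+\eta\Gamma/\sqrt d$, with $\Gamma$ a standard Gaussian matrix. We have $\E\|\Gamma\|\le2\sqrt d$ and $\E_\Gamma\|H\Gamma\|_F^2\le U^2ndk$. By Markov's inequality, with probability at least $1/2$ we have $W\in\mathcal W_k$ and $\|HW\|_F\le3U\eta\sqrt{nk}$.

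By the bound on the Gaussian density, the matrices $W$ with these two properties form a set of volume at least $\frac12(2\pi\eta^2/d)^{dk/2}$. On the other hand, $\mathcal W_k$ lies in the Frobenius ball of radius $2\sqrt k$, whose volume is at most $(8\pi e/d)^{dk/2}$. By Fubini's theorem, \eqref{eq:HW} and $d\le2\theta\beta n$,
\[
 \Prob\{k(H)\ge k\}\le2\,(4e/\eta^2)^{dk/2}e^{-3c_0nk/20}\le2e^{-c_0nk/10}\qquad(k_0\le k\le d).
\]

(3) \emph{Summation.} We have $\det(\lambda^{-2}I+H^TH/n)^{-1/2}\le\eta^{-d}\lambda^{k(H)}$. If $\gamma\le\min\{1/k_0,\,c_0/20\}$, then
\[ \E\lambda^{k(H)}\le\lambda^{k_0}+2\sum_{k\ge k_0}\big(\lambda e^{-c_0n/10}\big)^k\le2e^n .\qedhere \]
\end{proof}

\end{document}
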